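\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{oqn}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bn}{\mathbf n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Exponentially many minimal surfaces]{Morse theory and exponentially many\\ minimal surfaces with prescribed genus}
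\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable $3$-manifold with a bumpy metric contains at least $(3/2)^g$ embedded minimal surfaces of genus $g$, for every sufficiently large $g$. There is no curvature assumption, and all the areas are less than three times the first width. The proof reduces the area functional to a function on a configuration space of Costa--Hoffman--Meeks surfaces, and then applies the Morse inequalities.
\end{abstract}
\maketitle

\section{Introduction}

Every closed Riemannian $3$-manifold contains infinitely many embedded minimal surfaces \cite{Son}. Much less is known about how many there are of a given genus. In a $3$-sphere of positive Ricci curvature there are at least four minimal spheres \cite{WZ} and five minimal tori \cite{CL}. Chu, Li and Wang \cite{CLW1} developed a min-max theory for prescribed genus under positive Ricci curvature. In such a $3$-sphere it yields one surface of each genus \cite{Chu} and four of genus two \cite{CLW2}. For generic metrics on any closed $3$-manifold, Chu and Stern \cite{CS} found a sequence of minimal surfaces with bounded area and unbounded genus. In the presence of symmetry, Karpukhin, Kusner, McGrath and Stern obtained linearly many surfaces of genus $g$ in the round $S^3$ \cite{KKMS1}, and exponentially many non-orientable ones in the round $S^4$ \cite{KKMS2}. Chu \cite[\S1.1]{Chu} asked for the asymptotics of the count, also for bumpy metrics and general $3$-manifolds.

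\begin{oqn}
In a closed Riemannian $3$-manifold, how fast does the number of embedded minimal surfaces of genus $g$ grow with $g$?
\end{oqn}

We show that for a generic metric the growth is at least exponential, at a rate that depends on neither the manifold nor the metric. A metric is \emph{bumpy} if no closed immersed minimal surface has a non-zero Jacobi field. Bumpy metrics are $C^\infty$-generic \cite{Whi}. We write $\omega_1(M)$ for the first Almgren--Pitts width.

\begin{thm}\label{thm:main}
Let $M$ be a closed orientable $3$-manifold with a bumpy metric. For every sufficiently large $g$, $M$ contains at least $(3/2)^g$ distinct closed, connected, orientable, embedded minimal surfaces of genus $g$ and area less than $3\omega_1(M)$.
\end{thm}

Theorem \ref{thm:main} follows from a local statement, which finds all these surfaces near a single minimal surface of index one.

\begin{thm}[Counting near an index one surface]\label{thm:local}
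Let $\Sigma$ be a closed, connected, orientable, embedded minimal surface in an oriented Riemannian $3$-manifold, with Morse index one and nullity zero. For every sufficiently large $g$ there is a non-empty set $\mathcal M_g$ of closed, connected, orientable, embedded minimal surfaces of genus $g$ such that:
\begin{enumerate}
\item Each member of $\mathcal M_g$ has area less than $3\area(\Sigma)$. As $g\to\infty$, the members converge to $3\Sigma$ as varifolds.
\item If every member of $\mathcal M_g$ is non-degenerate, then $\#\mathcal M_g\ge(3/2)^g$.
\end{enumerate}
\end{thm}

\begin{rmk}
The lower threshold for $g$ depends on the metric. Non-degeneracy of the genus $g$ surfaces is needed because we use the Morse inequalities. In particular, we obtain no bound on the minimum of the count over \emph{all} metrics of positive Ricci curvature, which is the number $\mathfrak n_g(S^3)$ of \cite{Chu}. We do not claim that $3/2$ is optimal.
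\end{rmk}

\subsection{Main ideas}
As in \cite{CLW1,CLW2}, the minimal surfaces come from the topology of a space of surfaces. Our space is finite-dimensional, and the proof has three parts.

\begin{enumerate}
\item \emph{Cores that repel and can be told apart.} We join three nearly parallel copies of $\Sigma$ by $n$ tiny Costa--Hoffman--Meeks surfaces, called \emph{cores}. Cores of different genera have the same logarithmic growth at their ends. They therefore interact like charges of one sign, while remaining distinguishable. This is the reason for using three sheets: by \cite{Sch}, the catenoid is the only available neck between two. The middle sheet brings a resonance, which we resolve by an exact computation with Weierstrass data (Lemma \ref{lem:kappa}).

\item \emph{A global reduction.} We do not look for a balanced configuration of cores. Instead we solve the minimal surface equation, up to three obstructions per core, for \emph{every} configuration in a large open set $\cU$. The area becomes a function on $\cU$ whose critical points are minimal surfaces.

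\item \emph{Homologically independent cycles.} A small proportion of the cores is enough to keep a configuration inside $\cU$. The others can travel along parallel loops in $\Sigma$. The order of the loops spells a word, and words that differ cyclically give independent homology classes.
\end{enumerate}

Several ingredients come from earlier work. Describing the sheets by sums of Green's functions is the linearized doubling method of Kapouleas and Kapouleas--McGrath \cite{Kap,KM}. See also Traizet \cite{Tra} and Wiygul \cite{Wiy} for more than two sheets. Our energy $\Lambda$ is a form of the Coulomb energy of Chu--Stern \cite{CS}. They also used the index one hypothesis to obtain embeddedness, and they proposed Morse theory on configuration spaces as a source of further doublings. Costa--Hoffman--Meeks surfaces were used as building blocks by Hauswirth--Pacard \cite{HP}. The cocycles of \S\ref{sec:cycles} are in the spirit of the cells used by Fuks \cite{Fuk}.

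\subsection{Organization}
In \S\ref{sec:prelim} we introduce the cores and state three propositions. Theorem \ref{thm:main} is deduced from Theorem \ref{thm:local} in \S\ref{sec:main}, and Theorem \ref{thm:local} from the propositions in \S\ref{sec:morse}. The propositions are proved in \S\S\ref{sec:cycles}--\ref{sec:glue}. Appendix \ref{app} contains the Weierstrass computation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Fix $\Sigma$ as in Theorem \ref{thm:local}, with genus $\fg(\Sigma)$, area $|\Sigma|$ and distance function $d$. Homology has $\Z_2$-coefficients. Positive constants $c,C$ may change from line to line. They never depend on $n$ or on the configuration.

Let $J=\Delta+V$ be the Jacobi operator of $\Sigma$, where $V=|A|^2+\Ric(\nu,\nu)$. It has one positive eigenvalue, with eigenfunction $\phi_1>0$, and all its other eigenvalues are negative. Define the symmetric function $G$ by $JG(\cdot,p)=2\pi\delta_p$. It is smooth off the diagonal. Near the diagonal the Hadamard parametrix gives
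\begin{equation}\label{eq:green}
G=U\log d+R,\qquad U,R\text{ smooth},\qquad U=1+O(d^2).
\end{equation}
In particular $G\le C$. Put $\gamma(p)=R(p,p)$. By the eigenfunction expansion,
\begin{equation}\label{eq:sign}
\iint G\,d\mu\,d\mu\le0\ \text{ if }\int\phi_1\,d\mu=0,\qquad \iint G\,d\mu\,d\mu>0\ \text{ if }\mu=\phi_1\,dA,
\end{equation}
where $\mu$ is a signed measure of finite logarithmic energy.

\subsection{The cores}
Write points of $\R^3$ as $(\xi,z)$, with $r=|\xi|$, and set
\[
(\iota_1,\iota_2,\iota_3)=(-1,0,1),\qquad(\iota_1',\iota_2',\iota_3')=(1,-2,1).
\]
For $1\le k\le8$, let $\cC_k$ be the Costa--Hoffman--Meeks surface of genus $k$, suitably placed and scaled. We use the following known facts.
\begin{itemize}
\item[(C1)] \cite{Cos,HM} The surface $\cC_k$ is connected, complete, embedded and minimal, with finite total curvature. It is invariant under rotation by $2\pi/(k+1)$ about the $z$-axis. For some $R_0$ and $r_k>0$, its part in $\{r\le R_0\}$ is compact, and the rest consists of three graphs
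\[
u_{k,i}=\iota_i\log(r/r_k)+O(r^{-2}),\qquad u_{k,i+1}-u_{k,i}\ge1.
\]
\item[(C2)] \cite{Nay,Mor} The bounded Jacobi fields of $\cC_k$ form a space of dimension four. It is spanned by the fields $Z_1,Z_2$ of horizontal translation, the field $Z_3$ of rotation about the $z$-axis, and the field of vertical translation.
\end{itemize}
The fields $Z_1,Z_2,Z_3$ tend to zero on the ends. Let $\Gamma_k$ be the finite group of rotations about the $z$-axis that preserve $\cC_k$. Suppose a composition of a translation, a dilation and a rotation about this axis preserves $\cC_k$. Then it preserves the maximum and the barycentre of the curvature, so it belongs to $\Gamma_k$.

The unit normal points up on ends $1$ and $3$, and down on end $2$. We reverse the sign of functions on the middle end, and later on the middle sheet, so that they always describe upward displacements. A Jacobi field has \emph{profile} $(\Pi_i)$, where $\Pi_i=b_i\log r+c_i$, if it equals $\Pi_i+O(r^{-1})$ on the $i$-th end. Vertical translation has profile $(1,1,1)$. Dilation has profile $\iota_i(\log(r/r_k)-1)$. We need one more field.

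\begin{lem}\label{lem:kappa}
There are a number $\kappa_k>0$ and a $\Gamma_k$-invariant Jacobi field on $\cC_k$ with profile $\iota_i'(\log(r/r_k)-\kappa_k)$.
\end{lem}

The main point is the sign of $\kappa_k$. The proof is in Appendix \ref{app}.

\subsection{Configurations}
\begin{defn}
Let $\bn=(n_1,\dots,n_8)$ be non-negative integers with sum $n$. A \emph{configuration} is an unordered collection $P=\{(k_\alpha,p_\alpha,\theta_\alpha)\}_{\alpha=1}^n$ in which:
\begin{itemize}
\item the \emph{type} $k_\alpha$ takes the value $k$ exactly $n_k$ times;
\item the points $p_\alpha\in\Sigma$ are distinct;
\item the \emph{direction} $\theta_\alpha$ is a unit tangent vector at $p_\alpha$, taken modulo $\Gamma_{k_\alpha}$.
\end{itemize}
The configurations form a $3n$-manifold $\cP=\cP(\bn)$. We put
\begin{equation}\label{eq:genus}
\fg(\bn)=3\fg(\Sigma)-2+\sum_k(k+2)n_k,\qquad \sep(P)=\min_{\alpha\ne\beta}d(p_\alpha,p_\beta).
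\end{equation}
\end{defn}

We give $\cP$ the metric induced by the Levi-Civita connection of $\Sigma$. Define a continuous function $\Lambda$ on $\cP$ by
\begin{gather*}
\Lambda(P)=\max\Big\{\cE_P(x):\ x\in[0,1]^n,\ \sum x_\alpha^2=1\Big\},\\
\cE_P(x)=\sum_{\alpha\ne\beta}x_\alpha x_\beta G(p_\alpha,p_\beta)+\sum_\alpha x_\alpha^2\big(\gamma(p_\alpha)+\log(r_{k_\alpha}x_\alpha)\big).
\end{gather*}
Since $G\le C$, we have $\Lambda\le Cn$. Set $\ell=n^{-4}$ and $\sigma=n^{-20}$. For $c_0>0$ let
\[
\cU=\{\sep>\ell,\ \Lambda>c_0n\},\qquad \cU'=\{\sep>2\ell,\ \Lambda>\tfrac32c_0n\}.
\]

\subsection{Three propositions}
The first is topological.

\begin{prop}[Independent cycles]\label{prop:cycles}
There is $c_0>0$ with the following property. For every large $g$ there is $\bn$, with $\fg(\bn)=g$, such that the inclusion
\[
\{\sep>2\ell,\ \Lambda\ge3c_0n\}\hookrightarrow\cP(\bn)
\]
has rank at least $(3/2)^g$ in homology.
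\end{prop}

We fix this $c_0$. By \eqref{eq:genus}, $n\to\infty$ as $g\to\infty$. The second proposition determines the sizes $\tau_\alpha$ of the cores.

\begin{prop}[Sizes]\label{prop:sizes}
For $n$ large and $P\in\cU$, the function $\cE_P$ has a unique maximizer $x$, and $x_\alpha\ge1/n$ for all $\alpha$. Put
\[
\ep=e^{-\Lambda(P)},\qquad\tau_\alpha=\ep x_\alpha,\qquad w=\sum_\alpha\tau_\alpha G(\cdot,p_\alpha).
\]
Then:
\begin{enumerate}
\item The vector $\tau$ is a smooth function of the points $p_\alpha$, and $|d\tau|\le Cn^C\ep$.
\item On $B_{\ell/2}(p_\alpha)$, with $r=d(\cdot,p_\alpha)$,
\begin{equation}\label{eq:match}
w=\tau_\alpha\log\frac r{r_{k_\alpha}\tau_\alpha}+v_\alpha,\qquad v_\alpha(p_\alpha)=0,\qquad|\nabla v_\alpha|\le Cn^5\ep .
\end{equation}
Outside the discs $B_{2\sigma}(p_\alpha)$ we have $w\ge\ep$.
\item Let $\bH$ be the symmetric matrix with $\bH_{\alpha\beta}=G(p_\alpha,p_\beta)$ for $\alpha\ne\beta$ and $\bH_{\alpha\alpha}=\gamma(p_\alpha)+\log(r_{k_\alpha}\tau_\alpha)$. Let $\kappa=\operatorname{diag}(\kappa_{k_\alpha})$. Then $\bH+I$ and $\bH+\kappa$ have inverses of norm at most $C$.
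\end{enumerate}
\end{prop}

The third is the reduction to finite dimensions.

\begin{prop}[Reduction]\label{prop:glue}
For $n$ large there is a smooth family $\{S(P)\}_{P\in\cU}$ of closed, connected, orientable, embedded $C^2$ surfaces of genus $\fg(\bn)$. They converge to $3\Sigma$ as $n\to\infty$, and they satisfy:
\begin{enumerate}
\item $\area S(P)=3|\Sigma|-\pi\ep^2(1+\mathsf e(P))$, where $|\mathsf e|+|d\mathsf e|\le Cn^C\ep^{1/2}$.
\item If $P$ is a critical point of $\area S(\cdot)$, then $S(P)$ is minimal. If moreover $S(P)$ is non-degenerate, then $P$ is a non-degenerate critical point.
\item The map $P\mapsto S(P)$ is injective on $\cU'$.
\end{enumerate}
\end{prop}

Note that $\ep\le e^{-c_0n}$ on $\cU$. Thus every positive power of $\ep$ beats every power of $n$.

\section{Proof of Theorem \ref{thm:main} via Theorem \ref{thm:local}}\label{sec:main}

For a bumpy metric on a closed $3$-manifold, $\omega_1(M)$ is the area of a closed, embedded, two-sided minimal surface of multiplicity one and Morse index one \cite{MN,Zho}. Let $\Sigma$ be its unstable component. Then $\Sigma$ is orientable, has index one and nullity zero, and $|\Sigma|\le\omega_1(M)$. The members of the sets $\mathcal M_g$ in Theorem \ref{thm:local} are non-degenerate, because the metric is bumpy. Theorem \ref{thm:main} follows. \qed

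\section{Proof of Theorem \ref{thm:local}: Morse theory}\label{sec:morse}

Let $g$ be large, and take $\bn$ from Proposition \ref{prop:cycles}. Choose a smooth, convex, non-increasing function $b:(1,\infty)\to[0,\infty)$ that vanishes on $[2,\infty)$ and tends to $\infty$ at $1$. On $\cU$ define
\[
F=-\frac12\log\frac{3|\Sigma|-\area S(P)}\pi-B,\qquad B=\sum_{\alpha<\beta}b\big(d(p_\alpha,p_\beta)/\ell\big).
\]
By Proposition \ref{prop:glue}(1), the function $F+B-\Lambda$ and its differential tend to zero uniformly. Since $\Lambda\le Cn$, the set $\{F\ge2c_0n\}$ is a compact subset of $\cU$. We check that the barrier $B$ creates no critical points.

\begin{lem}\label{lem:repel}
The function $F$ has no critical point with $\sep(P)\le2\ell$.
\end{lem}

\begin{proof}
Let $p_1,p_2$ be a closest pair. Take conformal coordinates $\xi$ on a disc of fixed size, with uniformly controlled conformal factor $e^{2f}$. Arrange that $p_1,p_2$ lie on the $\xi^1$-axis, on opposite sides of the origin. Let $\eta\ge 0$ be a fixed cut-off function equal to $1$ near the origin. Move each point with velocity $Y=\eta\operatorname{sign}(\xi^1)\partial_1$, and transport its direction in parallel.

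For two nearby points $\xi,\xi'$, the distance changes at the rate
\[
\dot d=e^{f(\xi)}\frac{\langle\xi-\xi',Y-Y'\rangle}{|\xi-\xi'|}+O(d).
\]
The sign function is monotone and $\eta$ is Lipschitz, so $\dot d\ge-Cd$. For the pair $p_1,p_2$ we have $\dot d\ge c$. By \eqref{eq:green}, $\dot G\ge-C$ for every pair, and $\dot G\ge c/\ell$ for $p_1,p_2$. The maximizer $x$ is a critical point of $\cE_P$ on the unit sphere, and $x_\alpha\ge1/n$. Hence
\[
\dot\Lambda=\sum_{\alpha\ne\beta}x_\alpha x_\beta\dot G(p_\alpha,p_\beta)+\sum_\alpha x_\alpha^2\dot\gamma(p_\alpha)\ge cn^{-2}\ell^{-1}-Cn\ge1.
\]
By convexity, $|b'|$ is largest at the closest pair. Only pairs with $d<2\ell$ contribute to $B$, so
\[
-\dot B\ge\big|b'(d(p_1,p_2)/\ell)\big|\,(c/\ell-Cn^2)\ge0 .
\]
Therefore $\dot F>0$.
\end{proof}

Let $\mathcal M_g$ be the set of surfaces $S(P)$, where $P$ is a critical point of $F$ with $F(P)\ge2c_0n$. By Lemma \ref{lem:repel}, $B$ vanishes near each such $P$, and $P\in\cU'$. So these $P$ are critical points of the area, and by Proposition \ref{prop:glue} they give distinct minimal surfaces of genus $g$. The set in Proposition \ref{prop:cycles} is non-empty and lies in $\{F\ge3c_0n-1\}$. Hence $F$ attains a maximum, and $\mathcal M_g\neq\emptyset$. This proves (1).

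If all members of $\mathcal M_g$ are non-degenerate, then $F$ is a Morse function on $\{F\ge2c_0n\}$. Choose a regular value $t\in(2c_0n,2c_0n+1)$. The inclusion in Proposition \ref{prop:cycles} factors through the compact manifold $\{F\ge t\}$. The Morse inequalities give
\[
\#\mathcal M_g\ge\dim H_*(\{F\ge t\})\ge(3/2)^g .
\]
This proves (2). \qed

\section{Existence of homologically independent cycles}\label{sec:cycles}

We prove Proposition \ref{prop:cycles}. Points of types $1,2,3$ will travel, one point of each type $4,5,6$ will serve as a reference, and points of types $7,8$ will keep $\Lambda$ large.

\medskip\noindent\textbf{Step 1. Words.}
Consider the alphabet whose six letters are the types $1,2,3$, each either \emph{marked} or \emph{unmarked}. Give a letter of type $k$ the weight $k+2$. The number $a_W$ of words of weight $W$ satisfies
\[
a_W=2(a_{W-3}+a_{W-4}+a_{W-5}),\qquad a_3,\dots,a_7>0.
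\]
Since $2(1.55^{-3}+1.55^{-4}+1.55^{-5})>1$, induction gives $a_W\ge c\,(1.55)^W$ for $W\ge3$.

Take $W=\lfloor0.95g\rfloor$. Choose the triple $(n_1,n_2,n_3)$ of type multiplicities that is shared by the most words of weight $W$. Among those words, keep one from each class under cyclic rotation, and call the resulting set $\mathcal W$. As $1.55^{0.95}>1.51$, for large $g$ we have
\[
\#\mathcal W\ge cW^{-4}(1.55)^W\ge(3/2)^g .
\]
Put $m=n_1+n_2+n_3$ and $n_4=n_5=n_6=1$. Every large integer is a non-negative combination of $9$ and $10$, so we can choose $n_7,n_8$ with $\fg(\bn)=g$. Then $n':=n_7+n_8\ge g/210\ge n/100$.

\medskip\noindent\textbf{Step 2. Curves.}
Suppose $\fg(\Sigma)\ge1$. Choose an oriented simple closed curve $\mathsf a$, and a thin closed annulus $\mathsf A$ foliated by circles that each cross $\mathsf a$ once, transversely. Pick three points $o_4,o_5,o_6\notin\mathsf A$.

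If $\Sigma$ is a sphere, identify it conformally with $\mathbb C\cup\{\infty\}$. Let $(o_4,o_5,o_6)=(0,1,\infty)$ and let $\mathsf a$ be the oriented open arc $(-\infty,0)$. Let $\mathsf A$ be a thin annulus around $\{|\zeta|=2\}$, foliated by concentric circles.

For $P\in\cP$, set $\mathsf a(P)=\mathsf a$ in the first case. In the second, let $\mathsf a(P)$ be the image of $\mathsf a$ under the M\"obius map that takes $o_4,o_5,o_6$ to the points of $P$ of types $4,5,6$.

\medskip\noindent\textbf{Step 3. Cycles.}
Restrict $\phi_1dA$ to the complement of a small neighborhood of $\mathsf A\cup\{o_4,o_5,o_6\}$, and normalize it to a probability measure $\mu$. By \eqref{eq:sign}, if $\mathsf A$ and the neighborhood are thin enough, then $I_0:=\iint G\,d\mu\,d\mu>0$.

Sample $n'$ independent points with law $\mu$. Since $G\in L^2(\mu\otimes\mu)$, the average of $G$ over distinct pairs tends to $I_0$ in probability. The probability that two of the points are within $2\ell$ is at most $Cn^2\ell^2$. So we can fix $n'$ points in the support of $\mu$ that are more than $2\ell$ apart and satisfy
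\[
\sum_{\alpha\ne\beta}G(p_\alpha,p_\beta)\ge\tfrac12I_0\,n'^2 .
\]
Place the points of types $7,8$ there, and those of types $4,5,6$ at $o_4,o_5,o_6$, all with fixed directions.

Choose $m$ leaves of $\mathsf A$ at mutual distance at least $c/n$, numbered in their order along $\mathsf a$. Also choose a unit vector field on $\mathsf A$ which, on $\mathsf a\cap\mathsf A$, differs from the tangent of $\mathsf a$ modulo each of $\Gamma_1,\Gamma_2,\Gamma_3$. For a word $\mathsf w\in\mathcal W$, let $T_{\mathsf w}\subset\cP$ be the following set. A point whose type is the $j$-th letter ranges over the $j$-th leaf. If the letter is unmarked, its direction is given by the vector field. If it is marked, its direction is arbitrary. Thus $T_{\mathsf w}$ is a torus of dimension $m+|\mathsf w|$, where $|\mathsf w|$ is the number of marked letters.

On $T_{\mathsf w}$ we have $\sep>2\ell$. To estimate $\Lambda$, take $x_\alpha=n'^{-1/2}$ at the points of types $7,8$ and $x_\alpha=0$ at all others. This gives
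\[
\Lambda\ge\tfrac12I_0n'-C\log n\ge3c_0n,\qquad c_0:=I_0/1000 .
\]

\medskip\noindent\textbf{Step 4. Independence.}
For $\mathsf w'\in\mathcal W$, let $Y_{\mathsf w'}$ be the set of configurations $P$, together with a marking of some of the points of types $1,2,3$, such that:
\begin{itemize}
\item all points of types $1,2,3$ lie on $\mathsf a(P)$, and they spell $\mathsf w'$ along it (up to rotation, if $\mathsf a$ is closed);
\item the direction of each marked point is the tangent of $\mathsf a(P)$, modulo its group $\Gamma_k$.
\end{itemize}
This is a manifold without boundary, immersed in $\cP$ with codimension $m+|\mathsf w'|$. The immersion is proper. Indeed, the points of a configuration cannot collide, and in the case of the sphere both ends of $\mathsf a(P)$ are occupied. So the mod $2$ intersection number with $Y_{\mathsf w'}$ is well defined on $H_{m+|\mathsf w'|}(\cP)$.

Suppose $|\mathsf w|=|\mathsf w'|$. At an intersection of $T_{\mathsf w}$ with $Y_{\mathsf w'}$, each travelling point lies at the crossing of its leaf with $\mathsf a$. A point marked in $Y_{\mathsf w'}$ must be marked in $\mathsf w$, by the choice of the vector field. The two markings have the same size, so they agree. Hence there is no intersection unless $\mathsf w=\mathsf w'$. In that case there is exactly one, and it is transverse. The classes $[T_{\mathsf w}]$ are therefore linearly independent in $H_*(\cP)$. \qed

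\section{The sizes of the cores}\label{sec:sizes}

We prove Proposition \ref{prop:sizes}. Let $x$ be any maximizer of $\cE_P$, and define $\tau$ and $w$ from it. For each $\alpha$ with $x_\alpha>0$, the Lagrange condition reads
\begin{equation}\label{eq:EL}
\sum_{\beta\ne\alpha}\tau_\beta G(p_\alpha,p_\beta)+\tau_\alpha\big(\gamma(p_\alpha)+\log(r_{k_\alpha}\tau_\alpha)\big)=0 .
\end{equation}
Here the multiplier is identified by pairing the condition with $x$. Together with $|\nabla G|\le C/d$, this gives \eqref{eq:match} for such $\alpha$. If $x_\alpha=0$, maximality gives $w(p_\alpha)\le0$.

\medskip\noindent\textbf{Step 1. Positivity.}
For each $\alpha$ with $x_\alpha>0$, remove the disc of radius $e\,r_{k_\alpha}\tau_\alpha$ about $p_\alpha$, and call what remains $\Omega$. By \eqref{eq:match}, $w>0$ on $\partial\Omega$.

Suppose $w<0$ somewhere in $\Omega$. Then $\max(w,0)$ and $\min(w,0)\mathbf 1_\Omega$ are non-zero Lipschitz functions on $\Sigma$ with product zero. The form $\int|\nabla f|^2-Vf^2$ vanishes on each of them, and hence on their span. This is impossible, because the form is positive definite on $\phi_1^\perp$. So $w\ge0$ on $\Omega$, and $w>0$ there by the strong maximum principle. A point $p_\alpha$ with $x_\alpha=0$ would lie in $\Omega$, so all $x_\alpha$ are positive.

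\medskip\noindent\textbf{Step 2. Lower bounds.}
Let $\Omega'$ be the complement of the discs of radius $e^{\Lambda/2}\tau_\alpha$. On their boundary circles, \eqref{eq:match} gives
\[
w=\tau_\alpha\big(\Lambda/2+O(1)\big),\qquad r\partial_rw=\tau_\alpha(1+o(1)).
\]
The function $f=\log(w/\ep)$ satisfies $\Delta f+|\nabla f|^2+V=0$ on $\Omega'$. Integrating this equation, we get
\[
\int_{\Omega'}|\nabla f|^2\le C+Cn/\Lambda\le C .
\]
On each boundary circle, $f$ is constant up to $O(n^5\ep^{1/2})$ in the scaled $C^1$ norm. So $f$ extends to $\Sigma$ with $\|\nabla f\|_{L^2}\le C$. By the Cauchy--Schwarz inequality in polar coordinates, the means of $f$ over any two circles of radius $\sigma$ differ by at most $C\sqrt{\log n}$.

On $\partial B_\sigma(p_\alpha)$ we have
\begin{equation}\label{eq:circle}
w/\ep=x_\alpha\Big(\Lambda+\log\frac\sigma{r_{k_\alpha}x_\alpha}\Big)+O(n^{-15}).
\end{equation}
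The largest $x_\alpha$ is at least $n^{-1/2}$, and for this $\alpha$ the right side is at least $c\sqrt n$. Hence the mean of $f$ over \emph{every} circle of radius $\sigma$ is at least $\frac14\log n$. Now \eqref{eq:circle} and $\Lambda\le Cn$ give $x_\alpha\ge1/n$ for all $\alpha$. At a point outside the discs $B_{2\sigma}(p_\alpha)$, the Harnack inequality gives $w\ge cn^{1/4}\ep\ge\ep$. This proves (2).

\medskip\noindent\textbf{Step 3. The spectrum of $\bH$.}
Let $\mu_\alpha$ be the uniform probability measure on $\partial B_\sigma(p_\alpha)$. Then
\[
\iint G\,d\mu_\alpha d\mu_\beta=G(p_\alpha,p_\beta)+O(\sigma/\ell)\quad(\alpha\ne\beta),\qquad\iint G\,d\mu_\alpha d\mu_\alpha=O(\log n).
\]
Also $\bH_{\alpha\alpha}=-\Lambda+O(\log n)$. Applying \eqref{eq:sign} to $\sum y_\alpha\mu_\alpha$, we find
\[
\langle\bH y,y\rangle\le(-\Lambda+C\log n)|y|^2
\]
on a hyperplane. By \eqref{eq:EL}, $\bH x=0$. So $0$ is the top eigenvalue of $\bH$, and all the others are at most $-\Lambda/2$.

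By Lemma \ref{lem:kappa} and the min-max principle, the top eigenvalue of $\bH+\kappa$ is at least $\min_k\kappa_k>0$. The others are at most $-\Lambda/3$. The same argument applies to $\bH+I$. This proves (3).

\medskip\noindent\textbf{Step 4. Uniqueness and smoothness.}
Let $x'$ be another maximizer. For $0<s\le n$, Taylor's formula gives
\[
s^2\log s-\tfrac12(s^2-1)\le(1+\log n)(s-1)^2.
\]
Since $\langle x,x'\rangle\ge0$, the component of $x'$ orthogonal to $x$ has squared length at least $\frac12|x'-x|^2$. Therefore
\[
0=\cE_P(x')-\Lambda=\langle\bH x',x'\rangle+\sum_\alpha x_\alpha'^2\log\frac{x'_\alpha}{x_\alpha}\le\Big(-\frac\Lambda4+1+\log n\Big)|x'-x|^2 ,
\]
and so $x'=x$. A unique maximizer depends continuously on $P$. The Jacobian of \eqref{eq:EL} with respect to $\tau$ is $\bH+I$, so the implicit function theorem gives (1). \qed

\section{Gluing and the finite-dimensional reduction}\label{sec:glue}

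We prove Proposition \ref{prop:glue}. The cores are exponentially small, so we can afford to lose powers of $n$ in the estimates.

\subsection{The approximate surface}
Let $P\in\cU$, and let $z$ be the signed distance to $\Sigma$. Near $p_\alpha$ use Fermi coordinates $(\xi,z)$, where $\xi$ are the oriented normal coordinates on $\Sigma$ given by a representative of $\theta_\alpha$. Put $r=|\xi|$, and let $\Delta_0$ be the flat Laplacian in $\xi$. When working near $p_\alpha$ we write $\tau,k,v$ for $\tau_\alpha,k_\alpha,v_\alpha$.

Fix cut-off functions $\omega=\omega(r/\tau)$ and $\chi=\chi(r/\ell)$ such that
\begin{itemize}
\item $\omega=0$ for $r\le R_0\tau$, and $\omega=1$ for $r\ge2R_0\tau$;
\item $\chi=1$ for $r\le\ell/8$, and $\chi=0$ for $r\ge\ell/4$.
\end{itemize}
Let
\[
E_i=\tau u_{k,i}(\xi/\tau)-\iota_i\tau\log\frac r{r_k\tau}=O(\tau^3/r^2).
\]
Define $X_P$ to be $\tau\cC_k$ in each region $\{r\le R_0\tau\}$. Elsewhere it consists of three \emph{sheets}, the graphs over $\Sigma$ of
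\[
u_i=\iota_iw+\chi E_i-(1-\omega)\iota_iv .
\]
For $r\le\ell/8$ this reads $u_i=\tau u_{k,i}(\xi/\tau)+\omega\iota_iv$, so $X_P$ is smooth. By (C1) and Proposition \ref{prop:sizes}(2), we have $u_{i+1}-u_i\ge\ep/2n$. Hence $X_P$ is embedded. It is connected and orientable. Its Euler characteristic is $3(2-2\fg(\Sigma)-n)-\sum_\alpha(2k_\alpha+1)$, so its genus is $\fg(\bn)$.

Choose a weight $\rho>0$ on $X_P$ as follows. On $\{r\le R_0\tau\}$ it is $\tau$ times a fixed $\Gamma_k$-invariant function on $\cC_k$. It equals $r$ for $R_0\tau\le r\le\ell/4$, and then passes smoothly to the constant $\ell/3$. H\"older norms are taken on unit balls of the metric $\rho^{-2}g_{X_P}$. This metric has bounded geometry, and its area form $d\hat A$ has total mass at most $Cn^C$.

To differentiate in $P$, we identify nearby surfaces $X_P$. For $r\le\ell/3$ we use the coordinates $(\xi,z)/\tau$ of the core. For $r\ge0.4\ell$ we use the projection to $\Sigma$, and in between we interpolate. On the sheets, these identifications are induced by diffeomorphisms of $\Sigma$ whose $P$-derivatives have all spatial derivatives bounded by powers of $n$.

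\begin{defn}
A number, function or operator is $O^*(\mathsf b)$ if it and its first derivatives in $P$ are bounded by $Cn^C\mathsf b$. For functions and operators, the bound is in the above local H\"older norms, and $\mathsf b$ may vary from point to point.
\end{defn}

By \eqref{eq:green} and Proposition \ref{prop:sizes}, $\ep/n\le\tau\le\ep$ and $v=O^*(\ep r)$, and $u_i=O^*(\ep)$ on the sheets.

Let $\cH(\varphi)$ be $\rho^2$ times the mean curvature of the normal graph of $\varphi$ over $X_P$. We choose the sign so that $\cL=D\cH(0)$ is $\rho^2$ times the Jacobi operator. Let $\cL_\cC$ be $\rho^2$ times the Euclidean Jacobi operator of $\tau\cC_k$. It does not depend on $\tau$, and on the ends $\cL_\cC=\rho^2\Delta_0+O(\tau^2/r^2)$.

\begin{lem}\label{lem:approx}
We have $\cH(0)=O^*(\ep^2)$, and
\begin{equation}\label{eq:L}
\cL=\begin{cases}\cL_\cC+\omega\rho^2(J-\Delta_0)+O^*(\ep)&\text{for }r\le\ell/4,\\ \rho^2J+O^*(\ep)&\text{for }r\ge\ell/8\text{ and away from the points}.\end{cases}
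\end{equation}
Moreover $D^2\cH=O^*(\ep^{-1})$ on the ball $\|\varphi\|_{C^{2,1/2}}\le\ep^{5/4}$, and
\[
\area X_P=3|\Sigma|-\pi\ep^2+O^*(\ep^{5/2}).
\]
\end{lem}

\begin{proof}
Consider first $\{r\le2R_0\tau\}$, rescaled by $\tau^{-1}$. There the metric is Euclidean up to $O^*(\ep)$, and the surface is $\cC_k$ up to $O^*(\ep)$. Thus $\cH(0)=\tau O^*(\ep)$, and \eqref{eq:L} holds.

Next let $2R_0\tau\le r\le\ell/4$. The ambient metric is $g_\Sigma+dz^2+O(z)$, and $g_\Sigma$ is Euclidean up to $O(r^2)$. For a graph $u=O^*(\ep)$ with bounded slope, it follows that
\begin{equation}\label{eq:H}
\rho^2H(u)=\rho^2H_{\R^3}(u)+\rho^2(J-\Delta_0)u+O^*(\ep^2).
\end{equation}
Indeed, the remaining terms of $H(u)$ are bounded by $C(|u||\nabla^2u|+|\nabla u|^2+u^2)$. Now $u_i$ differs from a Euclidean minimal graph by $\iota_iv=O^*(\ep r)$, and by $(\chi-1)E_i=O^*(\ep^3)$. The nonlinear part of $H_{\R^3}$ is of cubic order, so
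\[
\rho^2H_{\R^3}(u_i)=\iota_i\rho^2\Delta_0v+O^*(\ep^2).
\]
Since $\Delta_0v=\Delta_0w$ and $\rho^2(J-\Delta_0)(\chi E_i)=O^*(\ep^3)$, we obtain
\[
\cH(0)=\iota_i\rho^2Jw+O^*(\ep^2)=O^*(\ep^2).
\]
The same comparison, applied to the coefficients of the Jacobi operator, gives \eqref{eq:L}. Elsewhere $\rho\ge\ell/4$, and both claims follow from $u_i=O^*(\ep)$ and $Jw=0$.

After rescaling by $\rho^{-1}$, $\cH(\varphi)$ is $\rho$ times a smooth function of the $2$-jet of $\varphi/\rho$. This gives the bound on $D^2\cH$.

For the area, cut along the circles $r=\varrho:=\ep^{1/2}$. Let $D$ be the union of the discs they bound, and put $L_\alpha=\log(\varrho/r_k\tau)$. Outside $D$, the area element of a sheet is
\[
1+\tfrac12(|\nabla u|^2-Vu^2)+O(|u||\nabla u|^2+|u|^3+|\nabla u|^4).
\]
The error term and the terms involving $E_i$ integrate to $O^*(\ep^3)$. Integrating by parts and using \eqref{eq:match}, we find that the outer area is
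\[
3|\Sigma\setminus D|-2\pi\sum_\alpha\tau_\alpha^2L_\alpha+O^*(\ep^{5/2}).
\]

Inside $D$, compare with the Euclidean cores. The term $\omega\iota_iv$ changes the area by $O^*(\ep^2\varrho)$. The ambient metric changes it by $3(|D|-n\pi\varrho^2)+O^*(\ep^3)$. The Euclidean area of $\tau\cC_k\cap\{r\le\varrho\}$ is half the flux of the position vector through its boundary. By (C1) this area is
\[
\sum_{i=1}^3\pi\Big(\varrho^2-\tfrac12\iota_i^2\tau^2+\iota_i^2\tau^2L_\alpha\Big)+O^*(\ep^3)=3\pi\varrho^2-\pi\tau^2+2\pi\tau^2L_\alpha+O^*(\ep^3).
\]
Adding the pieces and using $\sum\tau_\alpha^2=\ep^2$ gives the result.
\end{proof}

\subsection{The linear equation}
On the $\alpha$-th core let $K_{\alpha a}=(1-\omega)Z_a$, for $a=1,2,3$. Let $\mathcal K$ be the span of these $3n$ functions.

\begin{lem}\label{lem:linear}
There is a linear operator $\mathcal R:C^{0,1/2}(X_P)\to C^{2,1/2}(X_P)$, depending smoothly on $P$, such that $\mathcal R=O^*(1)$ and $\cL\mathcal Rf-f\in\mathcal K$ for all $f$.
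\end{lem}

\begin{proof}
We construct an approximate solution operator. Let $\|f\|\le1$.

\medskip\noindent\textbf{Step 1. The cores.}
The Jacobi operator of $\cC_k$ extends conformally to a self-adjoint elliptic operator on the compactified surface, with kernel given by (C2). Regard $\chi f\,d\hat A$ as a measure on this closed surface. Its mass is at most $C\log(\ell/\tau)\le Cn$.

Add a multiple of the Dirac mass at the top end and a combination of the $K_{\alpha a}\,d\hat A$, so as to make the measure orthogonal to the kernel. The coefficients are uniquely determined and are $O(n)$. This is because $Z_1,Z_2,Z_3$ are independent and vanish at that end, while the vertical translation field does not vanish there. Now apply the generalized Green's operator of a $\Gamma_k$-invariant conformal metric. Its kernel has a logarithmic singularity, and $1/r$ is comparable to the modulus of a local coordinate at each end. With the Schauder estimates, we obtain $\varphi_\alpha$ such that
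\[
\cL_\cC\varphi_\alpha-\chi f\in\mathcal K,\qquad\|\varphi_\alpha\|_{C^{2,1/2}(r\le\ell/3)}\le Cn^2 .
\]
The operator $\omega\rho^2(J-\Delta_0)$ has norm at most $C\ell^2$. So by \eqref{eq:L}, modulo $\mathcal K$,
\[
f-\cL\sum_\alpha\chi\varphi_\alpha=f'+f'',
\]
where $\|f''\|\le C\ell^2n^2$, and where $f'=O^*(1)$ vanishes for $r\le\ell/8$.

\medskip\noindent\textbf{Step 2. The sheets.}
Let $f'_i$ be the restriction of $f'$ to the $i$-th sheet, and put $\psi_i^0=J^{-1}(\rho^{-2}f_i')$. For $y,y'\in\R^n$ let
\[
\psi_i=\psi_i^0+\sum_\beta(\iota_iy_\beta+\iota_i'y_\beta')\,G(\cdot,p_\beta).
\]
For $t\in\R^n$, Lemma \ref{lem:kappa} gives a Jacobi field $W_\alpha$ on $\tau\cC_k$ with profile
\[
\Pi_i=\iota_iy_\alpha\Big(\log\frac r{r_k\tau}-1\Big)+\iota_i'y_\alpha'\Big(\log\frac r{r_k\tau}-\kappa_k\Big)+t_\alpha .
\]
The logarithmic terms of $\psi_i$ and $\Pi_i$ at $p_\alpha$ agree. Their constant terms agree exactly when
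\[
\psi_i^0(p_\alpha)+\iota_i\big((\bH+I)y\big)_\alpha+\iota_i'\big((\bH+\kappa)y'\big)_\alpha=t_\alpha,\qquad i=1,2,3 .
\]
The vectors $\iota,\iota',(1,1,1)$ form a basis of $\R^3$. By Proposition \ref{prop:sizes}(3), this system has a unique solution $(y,y',t)$, and the solution is $O^*(1)$. With this choice,
\[
\psi_i-\Pi_i=O^*(r),\qquad W_\alpha-\Pi_i=O^*(\tau/r).
\]

Define $\psi=W_\alpha$ for $r\le R_0\tau$. On the sheets define
\[
\psi=\psi_i+\chi(W_\alpha-\Pi_i)-(1-\omega)(\psi_i-\Pi_i).
\]
For $r\le\ell/8$ this is $W_\alpha+\omega(\psi_i-\Pi_i)$. For $2R_0\tau\le r\le\ell/8$, \eqref{eq:L} gives
\[
\cL\psi=\cL_\cC(\psi_i-\Pi_i)+\rho^2(J-\Delta_0)\psi+O^*(\ep)=\rho^2J\psi_i+O^*\Big(\frac{\tau^2}r+\tau r+\ep\Big).
\]
For $r\le2R_0\tau$ we have $\cL\psi=O^*(\ep)$. On the rest of the sheets, $\psi-\psi_i=O^*(\ep)$. Hence $\cL\psi=f'+O^*(\ep)$ everywhere.

\medskip\noindent\textbf{Step 3. Conclusion.}
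The linear map $f\mapsto\sum\chi\varphi_\alpha+\psi$ solves the equation modulo $\mathcal K$, up to an error operator of norm at most $1/2$. Both the map and the error are $O^*(1)$. Indeed, under our identifications the Green's operator of the core is fixed. The cut-offs, the coefficients of $J$ and the matrix $\bH$ depend smoothly on $P$, with polynomially bounded derivatives. A Neumann series now gives $\mathcal R$.
\end{proof}

Every choice above is $\Gamma_k$-equivariant and independent of the numbering of the points. So the construction depends only on $P\in\cP$.

\subsection{Proof of Proposition \ref{prop:glue}}
Write $\cH(\varphi)=\cH(0)+\cL\varphi+\mathcal Q(\varphi)$. By Lemmas \ref{lem:approx} and \ref{lem:linear}, the map
\[
f\mapsto-\cH(0)-\mathcal Q(\mathcal Rf)
\]
is a contraction of the ball $\|f\|\le\ep^{3/2}$. Its fixed point $f$ depends smoothly on $P$, and $\varphi=\mathcal Rf=O^*(\ep^2)$. Let $S(P)$ be the normal graph of $\varphi$. Then
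\begin{equation}\label{eq:mult}
\cH(\varphi)=\sum_{\alpha,a}\lambda_{\alpha a}(P)K_{\alpha a}
\end{equation}
for some numbers $\lambda_{\alpha a}(P)$, which depend smoothly on $P$.

The cores have size at least $\ep/n$, and the sheets are at least $\ep/2n$ apart. So $S(P)$ is embedded and diffeomorphic to $X_P$, and it converges to $3\Sigma$. Its area differs from that of $X_P$ by $O^*(\ep^4)$. Together with Lemma \ref{lem:approx}, this proves (1).

\medskip\noindent\textbf{Proof of (2).}
Use the following basis of $T_P\cP$: two unit velocities for each $p_\alpha$, with $\theta_\alpha$ transported in parallel, and the vectors $\tau_\alpha^{-1}\partial_{\theta_\alpha}$. We index it by $(\alpha,a)$. The sizes $\tau_\beta$ do not depend on the directions, and $d\tau$ is bounded by $Cn^C\ep$. On the supports of the $K_{\beta b}$, the surface $S(P)$ differs from the model cores by $O^*(\ep^2)$. Hence, on the support of $K_{\beta b}$, the normal velocity of $S(P)$ in the direction $(\alpha,a)$ is
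\begin{equation}\label{eq:velocity}
\delta_{\alpha\beta}Z_a+O(n^C\ep).
\end{equation}

By \eqref{eq:mult} and the first variation formula, $d\area S=-\mathbf M\lambda$. Here $\mathbf M$ is the matrix of pairings of the normal velocities with the $K_{\beta b}$. By \eqref{eq:velocity}, $\mathbf M$ is exponentially close to a block diagonal matrix with positive definite blocks
\[
\int_{\cC_k}(1-\omega)Z_aZ_b\,d\hat A.
\]
So $\mathbf M$ is invertible. At a critical point we therefore have $\lambda=0$, and $S(P)$ is minimal.

The Hessian of the area at such a point is $-\mathbf M\,d\lambda$. If a vector $Y\ne0$ lies in its kernel, then $d\lambda(Y)=0$. By \eqref{eq:mult}, the normal velocity of $S(P)$ in the direction $Y$ is then a Jacobi field. This field is non-zero, because $\mathbf M$ is invertible. So $S(P)$ is degenerate.

\medskip\noindent\textbf{Proof of (3).}
Suppose $S(P)=S(P')$, with $P,P'\in\cU'$. By (1), $\ep'/\ep\to1$. Each core of $S(P)$ has a point of curvature at least $c/\ep$. The curvature of $S(P')$ is at most $Cn^C\ep/\rho^2+C$, so this point lies within $Cn^C\ep$ of a point $p'_{\alpha'}$.

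On any ball of radius $n^C\ep$ around it, the surface is within $O(n^C\ep^2)$ of each of the two model cores, and it is close to each in $C^2$ after rescaling. By compactness the two types agree. The two placements also agree modulo $\Gamma_k$, up to $o(1)$ at the scale of the core. The Jacobi fields of translation, rotation and dilation are linearly independent. So the difference of the placements is at most a constant times the distance between the models. After renumbering, we get
\[
\delta:=\max_\alpha\big(d(p_\alpha,p_\alpha')+\tau_\alpha|\theta_\alpha-\theta_\alpha'|\big)\le Cn^C\ep^2 ,
\]
where directions are compared by parallel transport.

The short segment from $P$ to $P'$ lies in $\cU$. Integrate the velocity of $S$ along it, on the compact part of a core where the maximum $\delta$ is attained. The resulting displacement has size at most $C\delta$. By \eqref{eq:velocity}, its normal part is at least $c\delta$ somewhere. But the displacement carries the surface into itself, and the curvature there is at most $C/\tau_\alpha$. So its normal part is at most $C\delta^2/\tau_\alpha\le Cn^C\ep\,\delta$. Hence $\delta=0$, and $P=P'$. \qed

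\appendix
\section{Proof of Lemma \ref{lem:kappa}}\label{app}

We differentiate the Hoffman--Meeks deformation of $\cC_k$ (see \cite{HK}), and we compute everything we need directly. In this appendix $m=k+1$ and $p=1/m$. For small real $s,t$, put $\zeta_\pm=s\pm1$ and $Q=(\zeta-\zeta_+)(\zeta-\zeta_-)$. On the curve $\mathsf y^m=\zeta^{m-1}Q$, consider the Weierstrass data
\[
\mathsf g=a\,\frac{1-t\zeta}{\mathsf y},\qquad dh=\frac{1-t\zeta}Q\,d\zeta,\qquad a>0.
\]
The associated map is
\[
\xi^1+i\xi^2=\tfrac12\Big(\overline{\int dh/\mathsf g}-\int\mathsf g\,dh\Big),\qquad z=\operatorname{Re}\int dh .
\]
The ends lie over $\zeta_+$, $\infty$ and $\zeta_-$. For $s=t=0$ and the correct value of $a$, this is $\cC_k$ up to scale \cite{HM}.

\medskip\noindent\textbf{Step 1. Periods.}
The form $dh$ descends to the $\zeta$-sphere and has real residues, so $z$ is single-valued. The deck group multiplies $dh/\mathsf g$ and $\mathsf g\,dh$ by conjugate non-trivial characters, so these forms have no residues. The homology of the curve is generated by differences of lifts of $[0,\zeta_+]$ and of $[\zeta_-,0]$. The period conditions are therefore $a^2N_\pm=I_\pm$, where
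\[
I_\pm=\int_0^{1\pm s}x^{1-p}q_\pm^{\,p-1}\,dx,\qquad N_\pm=\int_0^{1\pm s}(1\mp tx)^2x^{p-1}q_\pm^{-p-1}\,dx,\qquad q_\pm=1-(x\mp s)^2 .
\]
Divergent integrals are understood by analytic continuation in the exponents, that is, as contour integrals.

At $s=t=0$ we have $I_\pm=\frac12B(1-\frac p2,p)$ and $N_\pm=\frac12B(\frac p2,-p)$, where $B$ is the Beta function. Hence
\[
a^2=\frac{\Gamma(1-\frac p2)^2\,\Gamma(1+p)}{\Gamma(1+\frac p2)^2\,\Gamma(1-p)}\le1 .
\]
The inequality holds because $\log\Gamma(1-x)-\log\Gamma(1+x)$ is convex on $[0,1)$ and vanishes at $0$.

Differentiating under the integral sign gives, to first order,
\[
\delta\log I_\pm=\pm\frac{(1-p)s}D,\qquad\delta\log N_\pm=\pm\big(2t+(1+p)s\big)D,\qquad D=\frac{\Gamma(\frac{1+p}2)\,\Gamma(1-\frac p2)}{\Gamma(\frac{1-p}2)\,\Gamma(1+\frac p2)} .
\]
By the implicit function theorem, the period conditions determine $a$ and $t$ as smooth functions of $s$. To first order,
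\[
\delta a=0,\qquad 2t=\big((1-p)D^{-2}-(1+p)\big)s .
\]
Euler's product for $\Gamma$ gives
\[
-\log D=\sum_{j\ge1}(-1)^{j-1}h_j,\qquad h_j=\log\frac{j+p}{j-p}.
\]
The sequence $h_j$ is strictly convex and decreases to zero, so this sum exceeds $h_1/2$. Thus $D^{-2}>(1+p)/(1-p)$, and $dt/ds>0$ at $s=0$.

\medskip\noindent\textbf{Step 2. Ends.}
We have
\[
z=A_+\log|\zeta-\zeta_+|-A_-\log|\zeta-\zeta_-|,\qquad A_\pm=\tfrac12(1-t\zeta_\pm).
\]
Near $\zeta_\pm$,
\[
r\sim C_\pm|\zeta-\zeta_\pm|^{-p},\qquad C_\pm=\frac{ma}4\,2^{-p}(1-t\zeta_\pm)^2|\zeta_\pm|^{p-1}.
\]
Near $\infty$, $r\sim\frac m{2a}|\zeta|^p$. So the ends at $\zeta_\pm$ and at $\infty$ are asymptotic, respectively, to
\[
z=\mp mA_\pm\log(r/C_\pm)\mp A_\mp\log2,\qquad z=-mt\log(2ar/m).
\]
At $s=0$ the outer ends are $z=\pm\frac m2\log(r/r_*)$, where $r_*=\frac{ma}4\,4^{-p}$.

The derivative of the family at $s=0$ is a Jacobi field. Divide it by $\frac m2\frac{dt}{ds}$. Its profile on both outer ends is then
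\[
\log(r/r_*)-2p\log2-2-(1-p)\frac{ds}{dt},
\]
and its profile on the middle end is
\[
-2\log(r/r_*)-2\log\big(a^24^{-p}/2\big).
\]
After adding a vertical translation, the profile becomes $\iota_i'(\log(r/r_*)-\kappa_k)$, with
\[
3\kappa_k=(1-p)\frac{ds}{dt}+2+(2+6p)\log2-2\log a^2>0 .
\]
Scaling the surface replaces $r_*$ by $r_k$ and leaves $\kappa_k$ unchanged. Averaging over $\Gamma_k$ makes the field invariant without changing its profile. \qed

\end{document}
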